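\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Free fermions at the edge of the Macdonald process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Koshida's free field approach to the Macdonald process gives determinantal formulas for four series of observables, and explains them by free fermions at the Schur limit $q=t$. We show that at the edge the free fermionic description holds for all $q,t\in[0,1)$. Every slowly varying function of the first $k$ rows, realized on the Fock space, is close to a free fermion operator. It follows that the multi-time correlation functions of any balanced Macdonald process agree with those of an explicit Schur process, up to an error that is uniform in the specializations. As an application, we prove that the first rows and the first columns converge to the Airy line ensemble in finite-dimensional distributions. For plane partitions, this proves the finite-dimensional form of a conjecture of Dimitrov and extends it from the Hall--Littlewood case to all $(q,t)$.
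\end{abstract}

\subjclass[2020]{05E05, 60C05, 60G55}
\keywords{Macdonald process, Schur process, vertex operator, Airy line ensemble}

\maketitle

\section{Introduction}

\subsection{Backgrounds}
We fix $q,t\in[0,1)$. Let $\Y$ be the set of partitions and $\Lambda$ the algebra of symmetric functions, with power sums $p_n$ and Macdonald functions $P_\lambda$, $Q_\lambda=b_\lambda P_\lambda$ \cite{Mac}. A specialization $\rho$ of $\Lambda$ is called nonnegative if
\begin{equation}\label{eq:nonneg}
\sum_{n\ge0}Q_{(n)}(\rho)z^n=e^{\gamma z}\prod_{j\ge1}\frac{(t\alpha_jz;q)_\infty}{(\alpha_jz;q)_\infty}(1+\beta_jz)
\end{equation}
with summable parameters $\alpha_j,\beta_j,\gamma\ge0$. Given nonnegative specializations $X^{(i)},Y^{(i)}$, the $N$-step Macdonald process \cite{BC,BCGS} is the probability measure on $\Y^N$ with weights proportional to
\begin{equation}\label{eq:process}
P_{\lambda^{(1)}}(X^{(1)})\prod_{i=1}^{N-1}\Bigl(\sum_{\nu\in\Y}Q_{\lambda^{(i)}/\nu}(Y^{(i)})P_{\lambda^{(i+1)}/\nu}(X^{(i+1)})\Bigr)Q_{\lambda^{(N)}}(Y^{(N)}).
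\end{equation}
We write $\E_{q,t}[f_1[1]\cdots f_N[N]]$ for the expectation of $\prod_if_i(\lambda^{(i)})$. At $q=t$ this is the Schur process, all of whose correlation functions are determinants \cite{OR}.

Koshida \cite[Theorems 1.3 and 1.4]{Kos} wrote the correlation functions of \eqref{eq:process} as matrix elements on a Fock space, and found a determinantal free field realization of the Macdonald operators. At one time this gives Fredholm determinants for four series of observables. At several times the formulas acquire cross factors that are not of Cauchy type, and the interpretation by free fermions is given only at $q=t$. It is asked in \cite{Kos} whether the approach can be used for asymptotics.

For general $(q,t)$, Borodin \cite{Bor} proved that the length of a single Macdonald-random partition has the same asymptotic law as in a Schur measure. More is known at $q=0$. Dimitrov \cite{Dim18} proved one-point convergence for Hall--Littlewood plane partitions and conjectured convergence to the Airy line ensemble. He later proved two-point convergence for the stochastic six-vertex model with small $t$ \cite{Dim23}. Aggarwal, Corwin and Hegde \cite{ACH} proved that the Hall--Littlewood line ensemble of that model converges to the Airy line ensemble, using its Gibbs property and the characterizations in \cite{DM,AH}. For general fixed $(q,t)$, we know of no Airy limit theorem that involves the second row, or two times.

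\subsection{Comparison of correlation functions}
We set
\[
\kappa_n:=\Bigl(\frac{1-t^n}{1-q^n}\Bigr)^{1/2},\qquad \sigma_n(\rho):=\kappa_n^2\,p_n(\rho),\qquad n\ge1 .
\]

\begin{defn}\label{def:balanced}
The process \eqref{eq:process} is \emph{balanced} if there are real numbers $\tau_1\le\dots\le\tau_N$ and nonnegative specializations $\rho^{(i)}$ with $\sum_np_n(\rho^{(i)})^2/n<\infty$ such that, for all $i$ and $n$,
\[
\sum_{j\le i}p_n(X^{(j)})=e^{n\tau_i}p_n(\rho^{(i)}),\qquad \sum_{j\ge i}p_n(Y^{(j)})=e^{-n\tau_i}p_n(\rho^{(i)}).
\]
Its \emph{matched Schur process} is the Schur process whose specializations have the power sums $\sigma_n(X^{(i)})$ and $\sigma_n(Y^{(i)})$. We write $\E^{\mathrm S}$ for its expectation.
\end{defn}

Examples are the Macdonald measures with $X=Y$ and all $\alpha_j,\beta_j<1$, the processes with positive Plancherel specializations (only $\gamma\neq0$), and the volume-weighted plane partitions of Subsection \ref{subsec:airy}. The matched Schur process may have negative weights. Then $\E^{\mathrm S}$ is an iterated sum, which converges by Proposition \ref{prop:corr}.

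Let $\Lip_k(\eps)$ be the set of functions $f:\Z^k\to\mathbb C$ with $|f|\le1$ and $|f(x)-f(y)|\le\eps\sum_j|x_j-y_j|$. We regard $f$ as the observable $\lambda\mapsto f(\lambda_1,\dots,\lambda_k)$.

\begin{thm}\label{thm:compare}
For every $k\ge1$ there is a function $\Omega_k$, depending only on $q,t,k$, with $\Omega_k(\eps)\to0$ as $\eps\to0$ and the following property. For every $N$, every balanced $N$-step Macdonald process and all $f_1,\dots,f_N\in\Lip_k(\eps)$,
\[
\bigl|\E_{q,t}[f_1[1]\cdots f_N[N]]-\E^{\mathrm S}[f_1[1]\cdots f_N[N]]\bigr|\le N\,\Omega_k(\eps).
\]
\end{thm}

The bound does not depend on the specializations, and no scaling regime is assumed. Thus the first $k$ rows of the two processes have the same joint law on every scale that tends to infinity, however slowly. The laws do differ on scale one: for a Plancherel measure with parameter $\gamma$, the empty partition has probability $e^{-\gamma^2/\kappa_1^2}$ in one model and $e^{-\gamma^2}$ in the other. They also differ in the bulk, since the mean sizes are $\gamma^2/\kappa_1^2$ and $\gamma^2$.

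\subsection{Free fermionic approximation of operators}
Theorem \ref{thm:compare} comes from a statement about operators. Let $\cF$ be the completion of $\Lambda$ in the Hall inner product, with $a_{-n}=p_n$ and $a_n=n\,\partial/\partial p_n$ for $n\ge1$. The algebra automorphism $U:p_n\mapsto p_n/\kappa_n$ carries the $(q,t)$ inner product to the Hall inner product. Hence the vectors $|\lambda\rangle:=b_\lambda^{1/2}UP_\lambda$ form an orthonormal basis of $\cF$, as do the Schur functions $s_\lambda$. For a bounded function $f$ on $\Y$, set
\[
\cO(f)|\lambda\rangle:=f(\lambda)|\lambda\rangle,\qquad \cO^{\mathrm S}(f)s_\lambda:=f(\lambda)s_\lambda .
\]
The first operator is the one studied in \cite{Kos}. The second is a function of the occupation numbers of free fermions.

Let $\mathfrak s$ be the Hilbert space of sequences with inner product $\langle v,w\rangle=\sum_n\bar v_nw_n/n$. Products and quotients of sequences are taken termwise. For $w\in\mathfrak s$, let $W(w)=\exp\sum_n(w_na_{-n}-\bar w_na_n)/n$ be the unitary Weyl operator. Given $\sigma\in\mathfrak s$, we center the two operators by
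\[
\bM^\sigma(f):=W(\sigma/\kappa)^*\cO(f)W(\sigma/\kappa),\qquad \bS^\sigma(f):=W(\sigma)^*\cO^{\mathrm S}(f)W(\sigma).
\]
Finally, put $\theta:=(1+\max(q,t))/2$ and
\[
B:=\sum_{n\ge1}\frac{\theta^n}{n}a_{-n}a_n,\qquad \|\xi\|_B^2:=\|\xi\|^2+\|B^{1/2}\xi\|^2 .
\]

\begin{thm}\label{thm:operator}
For every $k\ge1$, the quantity
\[
\omega_k(\eps):=\sup\bigl\{\|(\bM^\sigma(f)-\bS^\sigma(f))\xi\|:\ \sigma\in\mathfrak s,\ f\in\Lip_k(\eps),\ \|\xi\|_B\le1\bigr\}
\]
tends to zero as $\eps\to0$.
\end{thm}

The reason is that $|\kappa_n-1|\le C\theta^n$. The deformation essentially affects only the low modes $a_{\pm n}$, and a slowly varying observable almost commutes with these. For $k=1$ we combine this observation with the determinantal formula of \cite{Kos}. We pass from $k$ to $k+1$ with a vertex operator that inserts a new first row.

\subsection{Airy line ensemble}\label{subsec:airy}
Let $\cA_1>\cA_2>\cdots$ be the stationary Airy line ensemble \cite{PS,CH}. The points $(s,\cA_j(s))$, for $s$ in a finite set, form a determinantal process with the kernel
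\begin{equation}\label{eq:airy}
\begin{cases}
\displaystyle\int_0^\infty e^{-u(s-s')}\Ai(x+u)\Ai(y+u)\,du,& s\ge s',\\[2mm]
\displaystyle-\int_{-\infty}^0e^{-u(s-s')}\Ai(x+u)\Ai(y+u)\,du,& s<s'.
\end{cases}
\end{equation}

\begin{thm}\label{thm:airy}
Consider balanced $N$-step Macdonald processes indexed by $L\to\infty$, such that all parameters $\alpha_j,\beta_j$ of the $\rho^{(i)}$ are bounded by a constant less than $1$. Put $\sigma^{(i)}=\sigma(\rho^{(i)})$, and suppose that, for some $s_1<\dots<s_N$,
\[
L^{-3}\sum_nn^2\sigma^{(i)}_n\to1,\qquad L(\tau_i-\tau_1)\to s_i-s_1,\qquad i=1,\dots,N.
\]
Then, for every $k$,
\[
\Bigl(L^{-1}\Bigl(\lambda^{(i)}_j-2\sum_n\sigma^{(i)}_n\Bigr)\Bigr)_{i\le N,\,j\le k}\longrightarrow\bigl(\cA_j(s_i)\bigr)_{i\le N,\,j\le k}
\]
in distribution. The same holds for the columns if $\sigma^{(i)}_n$ is replaced by $(-1)^{n-1}p_n(\rho^{(i)})$ throughout.
\end{thm}

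For $N=1$, such an $L$ exists whenever $p_1(\rho)\to\infty$. In the Plancherel case one can take $L=\gamma^{1/3}$ for the rows, and the centering is $2\gamma$.

For $0<r<1$, consider the random plane partition of Vuleti\'c \cite{Vul}, whose diagonal slices $(\lambda^{(m)})_{m\in\Z}$ have weights proportional to
\[
\prod_{m\le0}P_{\lambda^{(m)}/\lambda^{(m-1)}}(r^{1/2-m})\prod_{m\ge0}Q_{\lambda^{(m)}/\lambda^{(m+1)}}(r^{1/2+m}).
\]

\begin{cor}\label{cor:pp}
Fix $v>0$, and put $K=(1-r)^{-1}$ and $h(v)=2\log\frac{(te^{-v/2};q)_\infty}{(e^{-v/2};q)_\infty}$. As $r\to1$,
\[
\frac{\lambda_j^{(\lfloor vK+sK^{2/3}\rfloor)}-Kh(v+sK^{-1/3})}{(2h''(v)K)^{1/3}}\longrightarrow\cA_j\Bigl(\frac{(2h''(v))^{1/3}}{2}\,s\Bigr)
\]
in finite-dimensional distributions in $(j,s)$. The same holds for the columns with $h(v)=2\log(1+e^{-v/2})$.
\end{cor}

For $q=t$ and the first row, this is the theorem of Ferrari and Spohn \cite{FS}. For $q=0$ and the columns, it is the first conjecture in \cite[Section 1.4]{Dim18}, away from the central slice and in the sense of finite-dimensional distributions.

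\subsection{Future directions}
Our results fall short of full edge universality in two respects.

\subsubsection{Unbalanced processes}
We expect Theorem \ref{thm:compare} to hold without the balance condition, but we do not prove this. Balance makes the centering operators unitary, and our proof depends on that. In particular, we do not recover the unbalanced cases of \cite{Bor,ACH}.

\subsubsection{Uniform convergence}
We do not prove tightness in the locally uniform topology, which is the topology in the conjecture of \cite{Dim18}.

\vspace{8pt}
The paper is organized as follows. Section \ref{sec:prelim} collects the facts we need about the Fock space. Section \ref{sec:first} treats the first row. In Section \ref{sec:lower} we treat the lower rows and prove Theorems \ref{thm:operator} and \ref{thm:compare}. In Section \ref{sec:airy} we prove Theorem \ref{thm:airy} and Corollary \ref{cor:pp}.

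Throughout, $0<\eps\le1$, and the constants $C$ depend only on $q,t,k$ and on any displayed subscripts. We drop the superscript $\sigma$ when it is fixed.

\section{Preliminaries on the Fock space}\label{sec:prelim}

\subsection{Coherent vectors and symbols}
For $w\in\mathfrak s$, put $e(w)=\exp\sum_nw_np_n/n\in\cF$. Then $a_ne(w)=w_ne(w)$ and
\begin{equation}\label{eq:weyl}
\begin{gathered}
\langle e(v),e(w)\rangle=e^{\langle v,w\rangle},\qquad W(u)^*a_nW(u)=a_n+u_n,\\
W(u)e(w)=e^{-\|u\|^2/2-\langle u,w\rangle}e(u+w).
\end{gathered}
\end{equation}
The map $W$ is strongly continuous. The \emph{symbol} of a bounded operator $T$ is
\[
\Sigma[T](v,w):=e^{-\langle v,w\rangle}\langle e(v),Te(w)\rangle .
\]
It determines $T$, since the matrix elements between the $p_\lambda$ are recovered from Taylor coefficients. By \eqref{eq:weyl},
\begin{equation}\label{eq:shift}
\Sigma[W(u)^*TW(u)](v,w)=\Sigma[T](v+u,w+u).
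\end{equation}
The Cauchy identity says that, for any specialization with $\sigma(\rho)\in\mathfrak s$,
\begin{equation}\label{eq:cauchy}
\langle\lambda|e(\sigma(\rho)/\kappa)\rangle=b_\lambda^{1/2}P_\lambda(\rho).
\end{equation}
The operator $B$ is diagonal, with $Bp_\lambda=\bigl(\sum_{i:\lambda_i>0}\theta^{\lambda_i}\bigr)p_\lambda$, and
\begin{equation}\label{eq:modes}
\|a_{\pm n}\xi\|^2\le2n\theta^{-n}\|\xi\|_B^2 .
\end{equation}

We also use the duality \cite[VI (5.1), (7.16)]{Mac}. Conjugation $\lambda\mapsto\lambda'$ turns a $(q,t)$-Macdonald process into a $(t,q)$-Macdonald process, in which each specialization $\rho$ is replaced by the one with power sums $(-1)^{n-1}\sigma_n(\rho)$. This exchanges the $\alpha_j$ and the $\beta_j$, and it preserves balance.

\subsection{Correlation functions}
Let $L_0=\sum_na_{-n}a_n$ be the degree operator. The following is a centered form of \cite[Theorem 1.3]{Kos}, in which every factor is bounded.

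\begin{prop}\label{prop:corr}
For a balanced process, put $\sigma^{(i)}=\sigma(\rho^{(i)})$ and $\delta_i=\tau_{i+1}-\tau_i$. For bounded $f_i$,
\[
\E_{q,t}[f_1[1]\cdots f_N[N]]=\bigl\langle1,\bM^{\sigma^{(N)}}(f_N)e^{-\delta_{N-1}L_0}\cdots e^{-\delta_1L_0}\bM^{\sigma^{(1)}}(f_1)1\bigr\rangle .
\]
The same formula with $\bS$ in place of $\bM$ gives $\E^{\mathrm S}$.
\end{prop}

\begin{proof}
Put $u^{(i)}=\sigma^{(i)}/\kappa$ and $T_i=W(u^{(i+1)})e^{-\delta_iL_0}W(u^{(i)})^*$. Definition \ref{def:balanced} gives
\begin{align*}
u^{(i+1)}_n-e^{-n\delta_i}u^{(i)}_n&=\kappa_ne^{-n\tau_{i+1}}p_n(X^{(i+1)}),\\
u^{(i)}_n-e^{-n\delta_i}u^{(i+1)}_n&=\kappa_ne^{n\tau_i}p_n(Y^{(i)}).
\end{align*}
Let $\Gamma_\pm(X)=\exp\sum_n\kappa_np_n(X)a_{\pm n}/n$. Applying \eqref{eq:weyl} to coherent vectors, we see that $T_i$ has the same matrix elements as a positive multiple of
\[
e^{-\tau_{i+1}L_0}\Gamma_-(X^{(i+1)})\Gamma_+(Y^{(i)})e^{\tau_iL_0}.
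\]
By the definition of the skew functions,
\[
\langle\mu|\Gamma_-(X)|\nu\rangle=(b_\mu/b_\nu)^{1/2}P_{\mu/\nu}(X),\qquad \langle\nu|\Gamma_+(Y)|\lambda\rangle=(b_\nu/b_\lambda)^{1/2}Q_{\lambda/\nu}(Y).
\]
Now expand the matrix element in the basis $|\lambda\rangle$, using \eqref{eq:cauchy} at the two ends. The factors $b_\lambda^{\pm1/2}$ and $e^{\pm\tau_i|\lambda|}$ cancel, and the weights are proportional to \eqref{eq:process}. Taking all $f_i=1$ fixes the constant. The computation for the Schur process is the same, with $u^{(i)}=\sigma^{(i)}$.
\end{proof}

\subsection{Locality in the Schur basis}
Let $R_m$ send $s_\lambda$ to $s_{(\lambda_2,\lambda_3,\dots)}$ if $\lambda_1=m$, and to zero otherwise.

\begin{lem}\label{lem:local}
Let $\sigma\in\mathfrak s$ and $f\in\Lip_k(\eps)$.
\begin{enumerate}
\item[(a)] $\|[a_{\pm n},\bS(f)]\|\le Cn^{3/2}\eps$.
\item[(b)] $\|\bS(f)\xi\|_B\le(1+C\eps)\|\xi\|_B$.
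\item[(c)] $\|[W(w),\bS(f)]\|\le C\eps\sum_nn^{1/2}|w_n|$.
\item[(d)] The vectors $\xi_m:=W(\sigma)^*R_mW(\sigma)\xi$ satisfy $\sum_m\|\xi_m\|_B^2\le C\|\xi\|_B^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Conjugation by $W(\sigma)$ changes $a_{\pm n}$ by a constant and $W(w)$ by a phase. So in estimating commutators we may take $\sigma=0$, and compute on the core $\Lambda$.

By the Murnaghan--Nakayama rule, $a_ns_\lambda=\sum\pm s_\mu$, summed over border strips $\lambda/\mu$ of size $n$. The entries of $[a_n,\cO^{\mathrm S}(f)]$ are at most $n\eps$ in modulus, and they vanish unless the strip meets the first $k$ rows. Given $\lambda$, such a strip is determined by its top row, so there are at most $k$ of them. Given $\mu$, it is determined by its bottom row, so there are at most $k+n-1$. The Schur test gives (a) for $a_n$, and taking adjoints gives it for $a_{-n}$.

Part (b) follows from (a) and Minkowski's inequality. Part (c) follows from (a) and Duhamel's formula when $w$ is finitely supported, and then in general by strong continuity.

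For (d), note that $\bigoplus_mR_m$ is an isometry. Only strips that meet the first row contribute to $\bigoplus_m[a_n,R_m]$, so by the same count this operator has norm at most $\sqrt n$. Hence $\sum_m\|a_n\xi_m\|^2\le2\|a_n\xi\|^2+2n\|\xi\|^2$. Multiply by $\theta^n/n$ and sum over $n$.
\end{proof}

\section{The first row}\label{sec:first}

\subsection{An exact identity of symbols}
We use one consequence of the determinantal formula.

\begin{thm}[{\cite[Corollary 5.4]{Kos}; see also \cite[Section 3]{Bor}}]\label{thm:indep}
Let $X,Y$ be formal variables, and consider the Macdonald measure with weights proportional to $P_\lambda(X)Q_\lambda(Y)$. The expectation of
\[
\prod_{i\ge1}\frac{1+uq^{\lambda_i}t^{1-i}}{1+ut^{1-i}},
\]
as a formal series in the $p_n(X),p_n(Y)$ with coefficients rational in $u,q,t$, does not depend on $q$.
\end{thm}

Indeed, in \cite{Kos} this expectation is a Fredholm determinant whose kernel does not contain $q$, divided by its value at $X=Y=0$.

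Following \cite[Section 5]{Bor}, we read the observable as a distribution function. Put $\pi_i=(1+q^{i-1/2})^{-1}$ for $i\in\Z$, with $\pi_i=\mathbf 1_{i\ge1}$ if $q=0$. For $a\in\{q,t\}$ and $s\ge0$, define
\[
\phi^a_s(\lambda):=\prod_{j\ge1}\bigl(1-(1-a^{\lambda'_j})\pi_{j-s}\bigr),\qquad \phi^a_{-1}:=0,
\]
where $0^0=1$. For $f\in\Lip_1(\eps)$, set $f^a:=\sum_{s\ge0}f(s)(\phi^a_s-\phi^a_{s-1})$.

\begin{lem}\label{lem:symbol}
We have $|f^a(\lambda)-f(\lambda_1)|\le C\eps$ for all $\lambda$, and
\begin{equation}\label{eq:symbol}
\Sigma[\bM(f^t)](v,w)=\Sigma[\bS(f^q)](\kappa v,\kappa w),\qquad v,w\in\mathfrak s .
\end{equation}
\end{lem}

\begin{proof}
The numbers $\phi^a_s(\lambda)\in[0,1]$ are nondecreasing in $s$. Since $\pi_i\ge1/2$ for $i\ge1$ and $\pi_i\le q^{1/2-i}$ for $i\le0$,
\[
\phi^a_s(\lambda)\le\Bigl(\frac{1+a}2\Bigr)^{\lambda_1-s}\quad(s<\lambda_1),\qquad 1-\phi^a_s(\lambda)\le\frac{q^{s-\lambda_1+1/2}}{1-q}\quad(s\ge\lambda_1).
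\]
So $\phi^a_s(\lambda)$ is the distribution function of a random integer $Z\ge0$ with $\E|Z-\lambda_1|\le C$, and $f^a(\lambda)=\E f(Z)$. This proves the first claim.

Next apply Theorem \ref{thm:indep} to the $(t,q)$-Macdonald measure of $\lambda'$, with $u=q^{s-1/2}$. The observable becomes $\phi^t_s(\lambda)$. By duality, $\E_{q,t}[\phi^t_s]$ is independent of $t$ when written in the variables $\sigma_n(X),\sigma_n(Y)$. It therefore equals its value at $t=q$, which is the expectation of $\phi^q_s$ in the Schur measure with these power sums. The case $q=0$ follows by continuity of each coefficient.

Each coefficient involves finitely many $\lambda$, so the same identity holds for $f^t$ and $f^q$. By \eqref{eq:cauchy} it reads
\[
\Sigma[\cO(f^t)](v,w)=\Sigma[\cO^{\mathrm S}(f^q)](\kappa v,\kappa w).
\]
Both operators are bounded, so this identity of Taylor series holds for all $v,w\in\mathfrak s$. Now use \eqref{eq:shift}.
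\end{proof}

\subsection{Rescaling of symbols}
For a bounded operator $T$ and $u\in[0,1]$, let $\cD_uT$ be the sesquilinear form on $\Lambda$ with the generating function
\[
(\cD_uT)(e(v),e(w))=e^{\langle v,w\rangle}\,\Sigma[T](\kappa^uv,\kappa^uw).
\]
When all $\kappa_n\le1$, this is the attenuation channel of quantum optics. Let $\Pi_R$ be the spectral projection of $B$ onto $[0,R]$.

\begin{lem}\label{lem:rescale}
Let $\xi,\xi'\in\Lambda$ lie in the range of $\Pi_R$ and have norm at most $1$. Then $|(\cD_uT)(\xi',\xi)|\le C_R\|T\|$. If the commutators $[a_{\pm n},T]$ are bounded, then
\[
|(\cD_1T)(\xi',\xi)-\langle\xi',T\xi\rangle|\le C_R\sum_n\theta^{n/2}\bigl(\|[a_n,T]\|+\|[a_{-n},T]\|\bigr).
\]
\end{lem}

\begin{proof}
Let $V:\Lambda\to\Lambda\otimes\Lambda$ be the algebra homomorphism
\[
p_n\mapsto\kappa_n^u\,p_n\otimes1+|1-\kappa_n^{2u}|^{1/2}\,1\otimes p_n .
\]
Let $Z$ be the unitary algebra automorphism that sends $p_n$ to $-p_n$ if $\kappa_n>1$ and fixes it otherwise. Comparing generating functions, we find
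\[
(\cD_uT)(\xi',\xi)=\langle V\xi',(T\otimes Z)V\xi\rangle .
\]
We also find that $V^*V$ is diagonal in the basis $p_\lambda$, with eigenvalues
\[
\prod_{i:\lambda_i>0}\bigl(\kappa_{\lambda_i}^{2u}+|1-\kappa_{\lambda_i}^{2u}|\bigr)\le\exp\Bigl(C\sum_{i:\lambda_i>0}\theta^{\lambda_i}\Bigr).
\]
This gives the first bound, with $C_R=e^{CR}$.

Since $a_{-n}e(w)=n\,\partial_{w_n}e(w)$, we have $n\,\partial_{w_n}\Sigma[T]=\Sigma[[T,a_{-n}]]$ and $n\,\partial_{\bar v_n}\Sigma[T]=\Sigma[[a_n,T]]$. Differentiating the generating function in $u$ therefore gives
\[
\frac{d}{du}(\cD_uT)(\xi',\xi)=\sum_n\frac{\kappa_n^u\log\kappa_n}{n}\Bigl((\cD_u[T,a_{-n}])(\xi',a_n\xi)+(\cD_u[a_n,T])(a_n\xi',\xi)\Bigr).
\]
The vectors $a_n\xi$ and $a_n\xi'$ lie in the range of $\Pi_R$ and have norm at most $(nR\theta^{-n})^{1/2}$. Apply the first bound and $|\log\kappa_n|\le C\theta^n$, and integrate over $u$.
\end{proof}

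\begin{prop}\label{prop:first}
Theorem \ref{thm:operator} holds for $k=1$.
\end{prop}

\begin{proof}
Put $\Delta(f)=\bM(f)-\bS(f)$. By Lemma \ref{lem:symbol}, $\bM(f^t)$ represents the form $\cD_1\bS(f^q)$, while
\[
\|\bM(f)-\bM(f^t)\|\le C\eps,\qquad \|\bS(f)-\bS(f^q)\|\le C\eps .
\]
Apply the first bound of Lemma \ref{lem:rescale} to $\bS(f^q)-\bS(f)$, and the second to $\bS(f)$. With Lemma \ref{lem:local}(a), this gives $\|\Pi_R\Delta(f)\Pi_R\|\le C_R\eps$. Since $\|(1-\Pi_R)\xi\|\le R^{-1/2}\|\xi\|_B$, we obtain
\begin{equation}\label{eq:weak}
|\langle\xi',\Delta(f)\xi\rangle|\le(C_R\eps+4R^{-1/2})\|\xi'\|_B\|\xi\|_B .
\end{equation}
Both $\bM$ and $\bS$ are $*$-homomorphisms, so
\[
\|\Delta(f)\xi\|^2=\langle\xi,\Delta(|f|^2)\xi\rangle-2\operatorname{Re}\langle\bS(f)\xi,\Delta(f)\xi\rangle .
\]
By \eqref{eq:weak} and Lemma \ref{lem:local}(b), $\omega_1(\eps)^2\le C_R\eps+CR^{-1/2}$. Let $\eps\to0$ and then $R\to\infty$.
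\end{proof}

\section{Vertex operators and the lower rows}\label{sec:lower}

\subsection{Boundedness of the modes}
Consider the vertex operator
\[
\Phi(z)=\sum_{m\in\Z}\Phi_mz^m:=\exp\Bigl(\sum_n\frac{\kappa_n}na_{-n}z^n\Bigr)\exp\Bigl(-\sum_n\frac{\kappa_n}na_nz^{-n}\Bigr).
\]
Operators of this type were introduced for Macdonald functions by Jing \cite{Jing}. Let $\psi(z)=\sum_m\psi_mz^m$ be the same operator with every $\kappa_n$ replaced by $1$. Its modes are the Bernstein operators, that is, free fermions, and $\psi_ms_\nu=s_{(m,\nu_1,\nu_2,\dots)}$ for $m\ge\nu_1$ \cite[I.5, Example 29]{Mac}.

\begin{lem}\label{lem:bounded}
We have $\|\Phi_m\|\le C$ for all $m$.
\end{lem}

\begin{proof}
Put $g(x)=(qx;q)_\infty/(tx;q)_\infty=\sum_jg_jx^j$ and $\Phi^*(w)=\sum_m\Phi_m^*w^{-m}$. We have $\exp\sum_n\kappa_n^2x^n/n=1/((1-x)g(x))$, and the normally ordered product of $\Phi(z)$ and $\Phi^*(z)$ is $1$. Hence
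\[
g(w/z)\Phi(z)\Phi^*(w)+\frac zw\,g(z/w)\Phi^*(w)\Phi(z)=\sum_{n\in\Z}(z/w)^n .
\]
Fix a unit vector $\xi\in\Lambda$, and put $x_m=\|\Phi_m^*\xi\|^2$ and $y_m=\|\Phi_m\xi\|^2$. The coefficient of $z^mw^{-m}$ gives
\begin{equation}\label{eq:car}
\sum_{j\ge0}g_j(x_{m+j}+y_{m-1-j})=1,\qquad m\in\Z .
\end{equation}
By the $q$-binomial theorem, the coefficients of $g$ and of $1/g=\sum_j\tilde g_jx^j$ are
\[
g_j=\prod_{i=1}^j\frac{t-q^i}{1-q^i},\qquad \tilde g_j=\prod_{i=1}^j\frac{q-tq^{i-1}}{1-q^i}.
\]
Both sequences decay exponentially. If $t\ge q$, then all $g_j\ge0$, and \eqref{eq:car} gives $x_m\le1$.

Suppose that $t<q$, so that all $\tilde g_j\ge0$. Only the $a_{\pm n}$ with $n\le d:=\deg\xi+|m|+1$ contribute to $x_m$ and $y_m$. When the other modes are deleted, $\Phi(z)$ with $|z|=1$ is $\exp(\frac12\sum_{n\le d}\kappa_n^2/n)$ times a Weyl operator. Hence $x_m,y_m\le Cd$. We may therefore apply $g(S)^{-1}g(S^{-1})^{-1}$ to \eqref{eq:car}, where $S$ is the shift in $m$. The result is
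\[
\sum_{j\ge0}\tilde g_j(x_{m-j}+y_{m-1+j})=g(1)^{-2},
\]
so that $x_m\le g(1)^{-2}$.
\end{proof}

The next lemma says that, as long as the new first row is close to $m$, the operator $\Phi_m$ moves each old row down by one place and changes it by a bounded amount. For $f\in\Lip_{k+1}(\eps)$, write $f_m:=f(m,\cdot)\in\Lip_k(\eps)$.

\begin{lem}\label{lem:band}
Let $\ell,J\ge1$ and $|j|\le J$, and let $\iota_m$ be the indicator of $\{|\lambda_1-m|\le2\ell\}$. Then
\[
\bigl\|\cO(\iota_m)\bigl(\cO(f)\Phi_{m-j}-\Phi_{m-j}\cO(f_m)\bigr)\bigr\|\le C_{\ell,J}\,\eps .
\]
\end{lem}

\begin{proof}
The creation factor of $\Phi(z)$ is multiplication by $\sum_nUQ_{(n)}z^n$. By the Pieri rule \cite[VI (6.24)]{Mac}, it adds a horizontal strip. The annihilation factor consists of adjoints of multiplication operators, so it only removes boxes. Hence $\langle\mu|\Phi_{m-j}|\lambda\rangle\ne0$ implies $d_i:=\lambda_i-\mu_{i+1}\ge0$ for all $i\ge1$. It also implies $|\mu|=|\lambda|+m-j$, that is,
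\[
\sum_{i\ge1}d_i=\mu_1-m+j .
\]
If $|\mu_1-m|\le2\ell$, it follows that $\sum_id_i\le2\ell+J$ and $|f(\mu)-f_m(\lambda)|\le(4\ell+J)\eps$.

Split the operator according to the value of $(\mu_1,d_1,\dots,d_k)$, for which there are at most $C_{\ell,J}$ possibilities. Each part is an orthogonal direct sum of blocks indexed by $(\lambda_1,\dots,\lambda_k)$. Each block is a compression of $\Phi_{m-j}$ multiplied by the constant $f(\mu)-f_m(\lambda)$. Lemma \ref{lem:bounded} completes the proof.
\end{proof}

\subsection{Fermions as dressed vertex operators}
Let $\sigma$ be finitely supported, and set
\[
\tilde\Phi_m=W(\sigma/\kappa)^*\Phi_mW(\sigma/\kappa),\qquad \tilde\psi_m=W(\sigma)^*\psi_mW(\sigma).
\]
For $|z|=1$, put $d_n(z)=(1-\kappa_n)z^n$ and $\cW(z)=W(d(z))$. Let $\cW_j$ be the coefficient of $z^j$ in the Fourier series of $\cW(z)$.

\begin{lem}\label{lem:dress}
For $\|\xi\|_B<\infty$ and $f\in\Lip_k(\eps)$,
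\begin{equation}\label{eq:Wbounds}
\begin{gathered}
\|\cW_j\xi\|_B\le C\|\xi\|_B,\qquad \|[\cW_j,\bS(f)]\|\le C\eps,\\
\sum_{|j|>J}\|\cW_j\xi\|\le CJ^{-1/2}\|\xi\|_B .
\end{gathered}
\end{equation}
Moreover, with $c=\exp\sum_n(1-\kappa_n^2)/(2n)$,
\begin{equation}\label{eq:dress}
\tilde\psi_m\xi=c\sum_{j\in\Z}\tilde\Phi_{m-j}\cW_j\xi .
\end{equation}
\end{lem}

\begin{proof}
The first two bounds hold for $\cW(z)$, by \eqref{eq:weyl} and Lemma \ref{lem:local}(c), and hence for its Fourier coefficients. Since $\cW(e^{i\vartheta})=e^{i\vartheta L_0}\cW(1)e^{-i\vartheta L_0}$, we have for $\xi\in\Lambda$
\[
\frac d{d\vartheta}\cW(e^{i\vartheta})\xi=i\,\cW(e^{i\vartheta})\sum_n\bigl(d_na_{-n}+\bar d_na_n+|d_n|^2\bigr)\xi .
\]
By \eqref{eq:modes}, this has norm at most $C\|\xi\|_B$. Parseval's identity gives $\sum_jj^2\|\cW_j\xi\|^2\le C\|\xi\|_B^2$, and this extends to all $\xi$ by density. The third bound follows by the Cauchy--Schwarz inequality.

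Both sides of \eqref{eq:dress} are now continuous in $\|\cdot\|_B$. So it suffices to take $\xi=e(w)$ and to pair with $e(v)$, for finitely supported $v,w$. Put $G(z)=\exp\sum_n(\bar\sigma_nz^n-\sigma_nz^{-n})/n$. By \eqref{eq:weyl} and \eqref{eq:shift}, $\langle e(v),\tilde\Phi_m\cW(\zeta)e(w)\rangle$ is the coefficient of $z^m$ in
\[
H(z,\zeta)=G(z)\,e^{\langle v,w+d\rangle-\|d\|^2/2-\langle d,w\rangle}\exp\sum_n\frac{\kappa_n}n\bigl(\bar v_nz^n-(w_n+d_n)z^{-n}\bigr),
\]
where $d=d(\zeta)$. This function is smooth on the two-dimensional torus. Hence the right side of \eqref{eq:dress} gives the coefficient of $z^m$ in
\[
cH(z,z)=G(z)\,e^{\langle v,w\rangle}\exp\sum_n\frac1n(\bar v_nz^n-w_nz^{-n}).
\]
This coefficient is $\langle e(v),\tilde\psi_me(w)\rangle$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:operator} and \ref{thm:compare}}

\begin{proof}[Proof of Theorem \ref{thm:operator}]
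We use induction on $k$, starting from Proposition \ref{prop:first}. By strong continuity we may assume that $\sigma$ is finitely supported. Let $f\in\Lip_{k+1}(\eps)$ and $\Delta=\bM(f)-\bS(f)$, and fix integers $\ell\ge2$ and $J\ge1$.

\emph{Step 1: a single mode.} We claim that, for all $m$ and $\zeta$,
\begin{equation}\label{eq:step1}
\bigl\|\bM(\iota_m)\bigl(\bM(f)\tilde\psi_m-\tilde\psi_m\bS(f_m)\bigr)\zeta\bigr\|\le\delta\,\|\zeta\|_B,
\end{equation}
where $\delta:=CJ^{-1/2}+C_{\ell,J}(\eps+\omega_k(\eps))$. Expand both terms by \eqref{eq:dress}. By Lemma \ref{lem:bounded}, \eqref{eq:Wbounds} and Lemma \ref{lem:local}(b), the indices $|j|>J$ contribute at most $CJ^{-1/2}\|\zeta\|_B$. For $|j|\le J$, write
\begin{align*}
\bM(f)\tilde\Phi_{m-j}\cW_j-\tilde\Phi_{m-j}\cW_j\bS(f_m)
={}&\bigl(\bM(f)\tilde\Phi_{m-j}-\tilde\Phi_{m-j}\bM(f_m)\bigr)\cW_j\\
&+\tilde\Phi_{m-j}\bigl(\bM(f_m)-\bS(f_m)\bigr)\cW_j\\
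&+\tilde\Phi_{m-j}[\bS(f_m),\cW_j].
\end{align*}
Apply this to $\zeta$ and multiply by $\bM(\iota_m)$. By Lemma \ref{lem:band}, the definition of $\omega_k$, and \eqref{eq:Wbounds}, the three terms are at most $\|\zeta\|_B$ times $C_{\ell,J}\eps$, $C\omega_k(\eps)$ and $C\eps$, respectively. This proves \eqref{eq:step1}.

\emph{Step 2: localization of the first row.} For $j\in\Z$, let $\chi_j(x)=\cos(\pi(x-j\ell)/2\ell)$ if $|x-j\ell|<\ell$, and $\chi_j(x)=0$ otherwise. Then $\sum_j\chi_j^2=1$. Put $\Delta_j=\bM(\chi_j)-\bS(\chi_j)$. Every finite sum $\frac12\sum_j\pm\chi_j$ belongs to $\Lip_1(2/\ell)$. Averaging over independent signs gives
\begin{equation}\label{eq:signs}
\sum_j\|\Delta_j\zeta\|^2\le4\,\omega_1(2/\ell)^2\,\|\zeta\|_B^2 .
\end{equation}
Let $\|\xi\|_B\le1$, and let $F_j=\bM(\mathbf 1_{|\lambda_1-j\ell|<\ell})$. We have $\|\Delta\xi\|^2=\sum_j\|\bM(\chi_j)\Delta\xi\|^2$ and
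\[
\bM(\chi_j)\Delta\xi=F_j\bigl(\Delta\bS(\chi_j)\xi+\bM(f)\Delta_j\xi-\Delta_j\bS(f)\xi\bigr).
\]
By \eqref{eq:signs} and Lemma \ref{lem:local}(b),
\begin{equation}\label{eq:step2}
\|\Delta\xi\|\le C\omega_1(2/\ell)+\Bigl(\sum_j\|F_j\Delta\bS(\chi_j)\xi\|^2\Bigr)^{1/2}.
\end{equation}

\emph{Step 3: summation.} Let $\xi_m$ be as in Lemma \ref{lem:local}(d). Since $\psi_m$ restores the row removed by $R_m$,
\[
\bS(\chi_j)\xi=\sum_m\chi_j(m)\tilde\psi_m\xi_m,\qquad \bS(f)\tilde\psi_m\xi_m=\tilde\psi_m\bS(f_m)\xi_m .
\]
The sum has at most $2\ell$ nonzero terms, and $F_j\le\bM(\iota_m)$ for each of them. The Cauchy--Schwarz inequality, \eqref{eq:step1} and Lemma \ref{lem:local}(d) now give
\[
\sum_j\|F_j\Delta\bS(\chi_j)\xi\|^2\le2\ell\,\delta^2\sum_{j,m}\chi_j(m)^2\|\xi_m\|_B^2\le C\ell\,\delta^2 .
\]
Together with \eqref{eq:step2}, this shows that
\[
\omega_{k+1}(\eps)\le C\omega_1(2/\ell)+C(\ell/J)^{1/2}+C_{\ell,J}(\eps+\omega_k(\eps)).
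\]
Let $\eps\to0$, then $J\to\infty$, and then $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compare}]
In Proposition \ref{prop:corr}, replace $\bM$ by $\bS$ one factor at a time, starting from the right. At the $i$-th step, the difference $\bM^{\sigma^{(i)}}(f_i)-\bS^{\sigma^{(i)}}(f_i)$ is applied to the vector
\[
e^{-\delta_{i-1}L_0}\bS^{\sigma^{(i-1)}}(f_{i-1})\cdots e^{-\delta_1L_0}\bS^{\sigma^{(1)}}(f_1)1,
\]
and all the factors on its left are contractions. The operators $e^{-\delta L_0}$ are contractions that commute with $B$. So by Lemma \ref{lem:local}(b), the $B$-norm of this vector is at most $(1+C\eps)^N$.

If $N\eps\le1$, the total error is at most $Ne^C\omega_k(\eps)$. If $N\eps>1$, it is at most $2\le2N\eps$. Take $\Omega_k(\eps)=e^C\omega_k(\eps)+2\eps$.
\end{proof}

\section{Applications}\label{sec:airy}

The analysis of the matched Schur process follows the usual lines \cite{PS,FS}. We include it because that process may have negative weights.

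\subsection{The correlation kernel}
Attach to $\lambda^{(i)}$ the particles $\lambda^{(i)}_j-j+1$, $j\ge1$. Define $\mathsf J^{(i)}_m$ by
\[
\sum_m\mathsf J^{(i)}_mz^m=\exp\sum_n\frac{\sigma^{(i)}_n}{n}(z^n-z^{-n}).
\]
By Wick's formula \cite[Theorem 1]{OR}, which does not use positivity, the point correlation functions under $\E^{\mathrm S}$ are determinants with the kernel
\begin{equation}\label{eq:kernel}
\cK(i,x;i',y)=\begin{cases}
\displaystyle\sum_{l\ge0}e^{-(l+1/2)(\tau_i-\tau_{i'})}\mathsf J^{(i)}_{x+l}\mathsf J^{(i')}_{y+l},&i\ge i',\\[2mm]
\displaystyle-\sum_{l<0}e^{-(l+1/2)(\tau_i-\tau_{i'})}\mathsf J^{(i)}_{x+l}\mathsf J^{(i')}_{y+l},&i<i'.
\end{cases}
\end{equation}
We now work under the hypotheses of Theorem \ref{thm:airy}, and put $b_i=2\sum_n\sigma^{(i)}_n$. In this section, constants may also depend on those hypotheses.

\begin{lem}\label{lem:J}
Let $m=b_i+xL\in\Z$. Then $L\mathsf J^{(i)}_m-\Ai(x)\to0$, uniformly for bounded $x$. For each $\eta>0$ and all large $L$, we have $|L\mathsf J^{(i)}_m|\le C_\eta e^{-\eta x}$ for all $x$.
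\end{lem}

\begin{proof}
We omit the index $i$. By \eqref{eq:nonneg},
\[
\sigma_n=\gamma\delta_{n,1}+\kappa_n^2\sum_j\alpha_j^n+(-1)^{n-1}\sum_j\beta_j^n .
\]
If $a\in(0,1)$ bounds the $\alpha_j$ and $\beta_j$, then $|\sigma_n|\le Ca^n\sigma_1$. The contributions of $\gamma$ and of the $\alpha_j$ to $\sigma_n$ are nonnegative, and
\[
\sum_n(-1)^{n-1}\beta^n(1-\cos n\vartheta)=\frac{\beta(1-\beta)(1-\cos\vartheta)}{(1+\beta)|1+\beta e^{i\vartheta}|^2}.
\]
It follows that
\begin{equation}\label{eq:descent}
\sum_n\sigma_n(1-\cos n\vartheta)\ge C^{-1}\sigma_1\vartheta^2,\qquad|\vartheta|\le\pi .
\end{equation}
These two bounds show that $\sigma_1$ is comparable to $\sum_nn^2\sigma_n$, and hence to $L^3$.

In the Cauchy integral for $\mathsf J_m$, substitute $z=e^{\zeta/L}$ with $\zeta=\eta+iy$. This gives
\[
L\mathsf J_m=\frac1{2\pi}\int_{-\pi L}^{\pi L}\exp\Bigl(\sum_n\frac{2\sigma_n}n\Bigl(\sinh\frac{n\zeta}L-\frac{n\zeta}L\Bigr)-x\zeta\Bigr)dy .
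\]
For fixed $\zeta$, the sum converges to $\zeta^3/3$. Its real part equals
\[
-\frac{2\eta}L\sum_n\sigma_n\Bigl(1-\cos\frac{ny}L\Bigr)+O_\eta(1),
\]
which is at most $C_\eta-\eta y^2/C$ by \eqref{eq:descent}. This proves the bound, and dominated convergence gives the limit.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:airy} and Corollary \ref{cor:pp}}

\begin{proof}[Proof of Theorem \ref{thm:airy}]
By duality it suffices to treat the rows. Choose $\eta>0$ with $2\eta<s_{i+1}-s_i$ for all $i$. By Lemma \ref{lem:J}, the rescaled kernel $L\,\cK(i,b_i+xL;i',b_{i'}+yL)$ converges to \eqref{eq:airy} with $(s,s')=(s_i,s_{i'})$, and it is bounded by $Ce^{-\eta(x+y)}$.

At each time, fix finitely many disjoint intervals that are bounded below in the rescaled coordinate, and count the particles in them. Consider the joint generating function of these counts under $\E^{\mathrm S}$, on the closed unit polydisc. It is the Fredholm series of \eqref{eq:kernel}. This is immediate for bounded intervals, and it extends to half-lines by strong convergence in Proposition \ref{prop:corr}. By Hadamard's inequality, the series converges boundedly to the corresponding series for \eqref{eq:airy}. Hence its Taylor coefficients converge.

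Consider an event $\{\lambda_j^{(i)}-j+1\le b_i+x_{ij}L\text{ for all }i\le N,\ j\le k\}$, with $x_{ij}\in(-\infty,\infty]$. It is a finite disjoint union of events that prescribe such counts. So its $\E^{\mathrm S}$-weight converges to the probability of $\{\cA_j(s_i)\le x_{ij}\text{ for all }i,j\}$.

Now let $g_1,\dots,g_N$ be compactly supported Lipschitz functions on $\mathbb R^k$ with $|g_i|\le1$. Put
\[
f_i(\lambda)=g_i\bigl(((\lambda_j-j+1-b_i)/L)_{j\le k}\bigr).
\]
Each $g_i$ is a uniform limit of linear combinations of indicators of lower orthants. By Proposition \ref{prop:corr}, $\E^{\mathrm S}$ is a multilinear form of norm at most one for the supremum norm. Therefore
\[
\E^{\mathrm S}[f_1[1]\cdots f_N[N]]\longrightarrow\E\prod_ig_i(\cA_1(s_i),\dots,\cA_k(s_i)).
\]
Since $f_i\in\Lip_k(C/L)$, Theorem \ref{thm:compare} gives the same limit for $\E_{q,t}$. Such test functions determine convergence in distribution, and the shifts $j-1$ are negligible on the scale $L$.
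\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pp}]
Let $0<m_1<\dots<m_N$ and $m_{N+1}=\infty$. The slices $\lambda^{(m_i)}$ form a Macdonald process with
\[
X^{(1)}=(r^{1/2},r^{3/2},\dots),\qquad Y^{(i)}=(r^{m+1/2})_{m_i\le m<m_{i+1}},
\]
and $X^{(i)}=0$ for $i\ge2$. It is balanced, with $\rho^{(i)}=(r^{(m_i+1)/2+j})_{j\ge0}$ and $\tau_i=-\frac{m_i}2\log r$. When $m_i/K\to v>0$, these variables stay bounded away from $1$.

Put $c_n=\kappa_n^2$ for the rows and $c_n=(-1)^{n-1}$ for the columns. In both cases,
\[
h(v)=2\sum_n\frac{c_n}ne^{-nv/2},\qquad \sigma_n^{(i)}=c_n\frac{r^{n(m_i+1)/2}}{1-r^n}.
\]
Since $(1-r^n)^{-1}=K/n+O(1)$ uniformly in $n$,
\[
2\sum_n\sigma^{(i)}_n=Kh(m_i/K)+O(1),\qquad \sum_nn^2\sigma^{(i)}_n=2Kh''(m_i/K)+O(1).
\]
Take $m_i=\lfloor vK+s_iK^{2/3}\rfloor$ and $L=(2h''(v)K)^{1/3}$. Then
\[
L(\tau_i-\tau_1)\longrightarrow\tfrac12(2h''(v))^{1/3}(s_i-s_1),
\]
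and Theorem \ref{thm:airy} applies.
\end{proof}

\begin{thebibliography}{BCGS16}

\bibitem[ACH24]{ACH} A. Aggarwal, I. Corwin and M. Hegde, \emph{Scaling limit of the colored ASEP and stochastic six-vertex models}, arXiv:2403.01341.

\bibitem[AH23]{AH} A. Aggarwal and J. Huang, \emph{Strong characterization for the Airy line ensemble}, arXiv:2308.11908.

\bibitem[Bor18]{Bor} A. Borodin, \emph{Stochastic higher spin six vertex model and Macdonald measures}, J. Math. Phys. \textbf{59} (2018); arXiv:1608.01553.

\bibitem[BC14]{BC} A. Borodin and I. Corwin, \emph{Macdonald processes}, Probab. Theory Related Fields \textbf{158} (2014), 225--400.

\bibitem[BCGS16]{BCGS} A. Borodin, I. Corwin, V. Gorin and S. Shakirov, \emph{Observables of Macdonald processes}, Trans. Amer. Math. Soc. \textbf{368} (2016), 1517--1558.

\bibitem[CH14]{CH} I. Corwin and A. Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. \textbf{195} (2014), 441--508.

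\bibitem[Dim18]{Dim18} E. Dimitrov, \emph{KPZ and Airy limits of Hall--Littlewood random plane partitions}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{54} (2018); arXiv:1602.00727.

\bibitem[Dim23]{Dim23} E. Dimitrov, \emph{Two-point convergence of the stochastic six-vertex model to the Airy process}, Comm. Math. Phys. \textbf{398} (2023); arXiv:2006.15934.

\bibitem[DM21]{DM} E. Dimitrov and K. Matetski, \emph{Characterization of Brownian Gibbsian line ensembles}, Ann. Probab. \textbf{49} (2021); arXiv:2002.00684.

\bibitem[FS03]{FS} P. L. Ferrari and H. Spohn, \emph{Step fluctuations for a faceted crystal}, J. Stat. Phys. \textbf{113} (2003), 1--46.

\bibitem[Jin94]{Jing} N. Jing, \emph{$q$-Hypergeometric series and Macdonald functions}, J. Algebraic Combin. \textbf{3} (1994), 291--305.

\bibitem[Kos19]{Kos} S. Koshida, \emph{Free field approach to the Macdonald process}, arXiv:1905.07087.

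\bibitem[Mac95]{Mac} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[OR03]{OR} A. Okounkov and N. Reshetikhin, \emph{Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram}, J. Amer. Math. Soc. \textbf{16} (2003), 581--603.

\bibitem[PS02]{PS} M. Pr\"ahofer and H. Spohn, \emph{Scale invariance of the PNG droplet and the Airy process}, J. Stat. Phys. \textbf{108} (2002), 1071--1106.

\bibitem[Vul09]{Vul} M. Vuleti\'c, \emph{A generalization of MacMahon's formula}, Trans. Amer. Math. Soc. \textbf{361} (2009), 2789--2804.

\end{thebibliography}

\end{document}
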